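\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\act}{\curvearrowright}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Prob}{Prob}

\title{Orbit equivalence rigidity for rigid actions\\ on manifolds and homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a stable orbit equivalence between two free ergodic volume preserving actions on manifolds is piecewise a diffeomorphism, provided one of them is strongly ergodic and preserves no probability measure on the projectivized tangent bundle. For affine actions on homogeneous spaces, the last condition is rigidity in the sense of Popa. No integrability is assumed, and the groups may be free. We deduce a complete classification, up to stable orbit equivalence, of the actions $\Gamma\act G/\Lambda$, where $G$ is a simple Lie group of any rank, $\Lambda$ is a lattice and $\Gamma$ is any countable Zariski-dense subgroup. For instance, the II$_1$ factor associated with two torsion-free lattices of $\mathrm{PSL}_2(\R)$ determines the corresponding pair of hyperbolic surfaces.
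\end{abstract}

\section{Introduction}

Relative property (T) goes back to the work of Kazhdan and Margulis on the pair $(\Z^2\rtimes\mathrm{SL}_2(\Z),\Z^2)$. Popa \cite{Pop} turned it into a property of actions: a probability measure preserving action $\Gamma\act(X,\mu)$ is \emph{rigid} if the inclusion $L^\infty(X)\subset L^\infty(X)\rtimes\Gamma$ has relative property (T). Rigidity produced the first II$_1$ factors with trivial fundamental group, and uncountably many orbit inequivalent actions of free groups \cite{GP}. The latter argument rests on separability. It shows that a family of actions meets many orbit equivalence classes, but does not say which of its members are equivalent.

\medskip

A large supply of rigid actions comes from homogeneous spaces. Ioana and Shalom \cite{IS} proved rigidity for many translation actions $\Gamma\act G/\Lambda$. Bouljihad \cite{Bou1,Bou2} showed that an affine action on $G/\Lambda$ is rigid exactly when $\Gamma$ preserves no probability measure on the projective space $\PP(\g)$, and used this to construct rigid actions of finitely generated non-amenable linear groups in characteristic zero. One then wants to classify these actions. How much of the space, and of the group, can be recovered from the orbits?

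\medskip

Answers are known in two situations. For lattices $\Gamma$ of higher rank they follow from Zimmer's cocycle superrigidity and the work of Furman \cite{Zim,Fur1,Fur2}. For dense subgroups whose translation action on $G$ itself is strongly ergodic they are due to Ioana \cite{Ioa}; see also \cite{BIS}. For lattices of $\mathrm{SO}(n,1)$, the rigidity theorems of Bader, Furman and Sauer \cite{BFS} need an integrability assumption on the cocycle. For free groups, cocycle superrigidity is simply false.

\medskip

In this paper we show that Bouljihad's criterion, together with strong ergodicity, forces the orbits to remember the differentiable structure. The space need not be homogeneous.

Manifolds are second countable and not necessarily compact. By a \emph{smooth action} $\Gamma\act(M,\mu)$ we mean an essentially free ergodic action of a countable group by $C^\infty$ diffeomorphisms, preserving an absolutely continuous probability measure $\mu$. We call it \emph{tangentially rigid} if no invariant probability measure on $\PP(TM)$ projects to $\mu$. For affine actions on real homogeneous spaces this is equivalent to rigidity, by the criterion above.

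A \emph{stable orbit equivalence} is a nonsingular Borel isomorphism between two sets of positive measure which identifies the restricted orbit relations. A measurable map is \emph{piecewise smooth} if its domain is, up to a null set, a countable union of Borel sets on each of which it agrees with a $C^\infty$ map defined on an open set. It then has a well defined derivative almost everywhere. It is \emph{piecewise a diffeomorphism} if these maps can be taken to be diffeomorphisms between open sets.

\begin{thm}\label{thmA}
Let $\Gamma\act(M,\mu)$ and $\Gamma'\act(M',\mu')$ be smooth actions. Assume that the second one is strongly ergodic and tangentially rigid. Then every stable orbit equivalence between them is piecewise a diffeomorphism. In particular, if one exists, then $\dim M=\dim M'$.
\end{thm}

The word ``piecewise'' cannot be dropped, since one can compose with any element of the full group. The conclusion fails badly without hypotheses: all ergodic smooth actions of $\Z$, in all positive dimensions, are orbit equivalent by Dye's theorem.

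For homogeneous spaces of simple groups we identify the pieces and obtain a complete classification.

\begin{thm}\label{thmB}
Let $G,G'$ be connected non-compact simple Lie groups with trivial centre. Let $\Lambda\subset G$, $\Lambda'\subset G'$ be lattices, and let $\Gamma\subset G$, $\Gamma'\subset G'$ be countable Zariski-dense subgroups. The following are equivalent:
\begin{itemize}
\item[(i)] $\Gamma\act G/\Lambda$ and $\Gamma'\act G'/\Lambda'$ are stably orbit equivalent;
\item[(ii)] there is an isomorphism $\tau:G\to G'$ such that $\tau(\Gamma)$ and $\tau(\Lambda)$ are conjugate either to $\Gamma'$ and $\Lambda'$ respectively, or to $\Lambda'$ and $\Gamma'$ respectively.
\end{itemize}
Moreover, the map $\Gamma\backslash G/\Lambda\to\Gamma'\backslash G'/\Lambda'$ defined by any stable orbit equivalence is induced, almost everywhere, by a map $x\mapsto a\,\tau(x)^{\pm1}b$ with $\tau$ an isomorphism and $a,b\in G'$.
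\end{thm}

In the first case of (ii) the actions are conjugate. The second case, which already appears in higher rank \cite{Fur2}, occurs only when $\Gamma$ is a lattice. The theorem covers lattices of rank one, discrete subgroups of infinite covolume and all dense subgroups. With the uniqueness of Cartan subalgebras proved by Popa and Vaes \cite{PV}, it classifies the corresponding factors.

\begin{cor}\label{corC}
In Theorem \ref{thmB}, assume that $G$ has real rank one and that $\Gamma$ is discrete. Then $L^\infty(G/\Lambda)\rtimes\Gamma$ and $L^\infty(G'/\Lambda')\rtimes\Gamma'$ are stably isomorphic if and only if (ii) holds. These factors then have trivial fundamental group.
\end{cor}

Thus, for torsion-free lattices $\Gamma,\Lambda$ of $\mathrm{PSL}_2(\R)$, the factor determines the unordered pair of surfaces $\{\Gamma\backslash\mathbb H^2,\Lambda\backslash\mathbb H^2\}$ up to isometry, although Mostow rigidity fails for each of them.

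\medskip

The main tool is a regularity theorem for maps which send orbits into orbits. Let $\Gamma\act(M,\mu)$ be a smooth action, and let a countable group $\Gamma'$ act by diffeomorphisms on a manifold $M'$. No measure is given on $M'$. A \emph{morphism} is a pair formed by a Borel map $f:M\to M'$ and a Borel cocycle $c:\Gamma\times M\to\Gamma'$ such that
\[f(\gamma x)=c(\gamma,x)f(x)\quad\text{almost everywhere.}\]
A \emph{field} is a Borel family of probability measures $m_x$ on $\PP(T_{f(x)}M')$. It is \emph{equivariant} if the derivative of $c(\gamma,x)$ at $f(x)$ sends $m_x$ to $m_{\gamma x}$, for every $\gamma$ and almost every $x$. We call the morphism \emph{rigid} if it has no equivariant field.

\begin{thm}\label{thmD}
If $\Gamma\act(M,\mu)$ is strongly ergodic and $(f,c)$ is a rigid morphism, then $f$ is piecewise smooth.
\end{thm}

\begin{prop}\label{propE}
If $(f,c)$ is a rigid morphism, $f$ is piecewise smooth and $Df=0$ almost everywhere, then $f$ takes countably many values on a conull set.
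\end{prop}

We now explain the proof of Theorem \ref{thmD}. Along a long random path in an orbit, some directions of $M$ are hardly expanded, while any given vector of $M'$ is likely to be expanded exponentially. Transporting $f$ along the path shows that certain components of $f$, restricted to certain lines, are much closer to polynomials than one knew a priori. Different paths provide enough components and lines to conclude the same for $f$ itself. So any H\"older estimate improves itself. The difficulty is that $c$ is only measurable, so that each estimate holds only on most of a ball. Strong ergodicity keeps the exceptional sets from growing under iteration.

Several ideas come from elsewhere. The absence of invariant measures on projective bundles, in the form of uniform expansion, underlies the measure rigidity theorems of \cite{BR,BEFR} and the spectral estimates of \cite{DD}. Deducing regularity from regularity in several directions is in the spirit of Journ\'e's lemma \cite{Jou}. We use Campanato's method of polynomial approximation \cite{Cam}, the self-correction argument of Rubinfeld and Sudan \cite{RS}, and a maximality argument for local spectral gap as in \cite{BIS}. Our method does not treat the $p$-adic factors allowed in \cite{Bou2}.

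\medskip

The paper is organized as follows. Section 2 collects facts on Lyapunov exponents and finite differences. Theorem \ref{thmD} and Proposition \ref{propE} are proved in Section 3. Section 4 contains the proofs of Theorems \ref{thmA} and \ref{thmB} and the application to von Neumann algebras.

\section{Preliminaries}

\subsection{Lyapunov exponents}

Let $T_1,\dots,T_q$ be measure preserving involutions of a standard probability space $(X,\mu_X)$ which generate an ergodic group. Let $B_i:X\to\mathrm{GL}_d(\R)$ be bounded Borel maps with $B_i(T_ix)=B_i(x)^{-1}$. For a sequence $\omega=(i_1,i_2,\dots)$ of independent uniform indices, put $T^n_\omega=T_{i_n}\cdots T_{i_1}$ and
\[B^n_\omega(x)=B_{i_n}(T^{n-1}_\omega x)\cdots B_{i_1}(x),\qquad
W_\omega(x)=\Big\{v:\limsup_n\tfrac1n\log|B^n_\omega(x)v|\le0\Big\}.\]

Besides Oseledets' theorem we use two classical results.
\begin{itemize}
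\item (Furstenberg and Kifer; see \cite[Ch.~III, Theorem 1.2]{Kif}.) There is a finite filtration by invariant measurable subbundles, independent of $\omega$, with the following property. For almost every $x$ and every $v\ne0$, the growth rate of $|B^n_\omega(x)v|$ is almost surely the top exponent of the smallest subbundle of the filtration which contains $v$.
\item (Ledrappier \cite{Led}.) If all exponents of such a cocycle are equal, then every stationary measure on the projective bundle which projects to $\mu_X$ is invariant.
\end{itemize}

\begin{lem}\label{lyap}
For almost every $x$ the following hold.
\begin{itemize}
\item[(i)] For every linear form $\xi\neq0$, almost surely $\xi$ does not vanish on $W_\omega(x)$.
\item[(ii)] Assume that no Borel family of probability measures $m_y$ on $\PP(\R^d)$ satisfies $m_{T_iy}=B_i(y)_*m_y$ almost everywhere for all $i$. Then for every $a\ne0$, almost surely $a\notin W_\omega(x)$.
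\end{itemize}
\end{lem}

\begin{proof}
Let $L$ be a non-zero invariant subbundle. The function $\log|\det B_i(x)|_{L_x}|$ changes sign under $T_i$, so its integral is zero. Hence the exponents of $L$ have sum zero. The top one is non-negative, and it vanishes only if they all do. Under the assumption of (ii), Ledrappier's theorem excludes this, and (ii) follows from the filtration.

Applied to the dual cocycle, the same reasoning shows that every $\xi\ne0$ almost surely has non-negative growth rate. By Oseledets' theorem the forms vanishing on $W_\omega(x)$ have negative growth rate. This gives (i).
\end{proof}

\subsection{Polynomial approximation on most of a ball}

Let $f:\R^d\to\R^{d'}$ be a Borel map with $|f|\le1$. Put $\vartheta=2^{-d-2}$. We say that a polynomial $Q$ \emph{fits $f$ on a ball $B$ within $t$} if $|f-Q|\le t$ outside a subset of $B$ of Lebesgue measure at most $\vartheta|B|$.

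A polynomial of bounded degree is controlled on a ball by its values on any half of that ball (the Remez inequality). We use this in the following form. Suppose that $Q,\tilde Q$ have degree less than $m$ and fit $f$ within $t$ on $B(x,r)$ and $B(z,\tilde r)$ respectively, where $B(z,\tilde r)\subset B(x,r)$ and $\tilde r\ge r/2$. Then
\begin{equation}\label{remez}
|D^j(Q-\tilde Q)|\le C(d,d',m)\,t\,r^{-j}\quad\text{on }B(x,r),\text{ for all }j\ge0.
\end{equation}

Write $\Delta_hf(y)=f(y+h)-f(y)$ and $B_R=B(0,R)$.

\begin{lem}\label{test}
There are $R,\eta_0,C>0$, depending only on $d,d',m$, with the following property. If $|\Delta_h^mf(y)|\le t$ for all $(y,h)\in B_R\times B_R$ outside a set of measure $\eta_0$, then a polynomial of degree less than $m$ fits $f$ on $B_1$ within $Ct$.
\end{lem}

\begin{proof}
We treat each coordinate of $f$ separately and take $R=m^2+m+2$. Write $D(y,h)=\Delta_h^mf(y)=\sum_{i=0}^m e_if(y+ih)$, where $e_0=\pm1$. Call $(y,h)$ good if $|D(y,h)|\le t$. Summing $e_ie_jf(y+ih+ja+ijb)$ in two ways gives
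\begin{equation}\label{grid}
\sum_{j=0}^me_jD(y+ja,h+jb)=\sum_{i=0}^me_iD(y+ih,a+ib).
\end{equation}

Fix any $y\in B_1$. Take $b=0$, and let $h,a$ be independent and uniform in $B_{m+1}$. The pairs in \eqref{grid} with $i\geq1$ or $j\ge1$ have laws of bounded density on $B_R\times B_R$. So they are all good with probability at least $1-C\eta_0$, and then $|D(y,h)-D(y,a)|\le2^{m+1}t$. Let $\sigma(y)$ be the smallest median of $D(y,\cdot)$ on $B_{m+1}$. It follows that $|D(y,a)-\sigma(y)|\le2^{m+1}t$ with probability at least $1-2C\eta_0$.

Now fix any $y,h$ with $y,y+mh\in B_1$, and let $a,b$ be independent and uniform in $B_1$. If $\eta_0$ is small, then with positive probability all the pairs $(y+ja,h+jb)$ with $j\ge1$ are good, and $|D(y+ih,a+ib)-\sigma(y+ih)|\le2^{m+1}t$ for all $i$. By \eqref{grid},
\[|\Delta_h^m(f-e_0\sigma)(y)|\le Ct.\]
This holds for every progression in $B_1$. By Whitney's inequality in several variables \cite{Bru}, the bounded function $f-e_0\sigma$ is within $Ct$ of a polynomial of degree less than $m$ almost everywhere on $B_1$. Finally $|\sigma|\le t$ outside a set of measure $C\eta_0$, which we can make as small as we wish.
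\end{proof}

\begin{lem}\label{lower}
Let $0<\beta<k+1\le m$, and let $\varphi>0$ be an increasing function with $\varphi(2r)\le2^\beta\varphi(r)$. Suppose that, for every $r\le r_1$, a polynomial of degree less than $m$ fits $f$ on $B(x,r)$ within $t\varphi(r)$. Then, for every $r\le r_1$, a polynomial of degree at most $k$ fits $f$ on $B(x,r)$ within $Ct\varphi(r)+C(r/r_1)^{k+1}$. Here $C$ depends only on $d,d',m,k,\beta$.
\end{lem}

\begin{proof}
Let $Q_i$ be the polynomial for the radius $2^ir$, $0\le i\le I$, where $r_1/2<2^Ir\le r_1$. For $j\ge k+1$, inequality \eqref{remez} and the bound $|f|\le1$ give
\[r^j|D^j(Q_i-Q_{i+1})(x)|\le Ct\varphi(r)2^{-i(k+1-\beta)},\qquad
r^j|D^jQ_I(x)|\le Ct\varphi(r)+C(r/r_1)^{k+1}.\]
Sum over $i$, and remove from $Q_0$ its terms of degree greater than $k$ at $x$.
\end{proof}

\subsection{An identity for finite differences}

Let $\mathsf T_uf(y)=f(y+u)$. The operators $\mathsf T_u$ and $\Delta_h$ all commute.

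\begin{lem}\label{alg}
Given $d,d',k$ and $\delta>0$, there are an integer $m>k$, a constant $C$ and a finite set $\Xi$ of unit linear forms on $\R^d$ with the following property. Let $v_{\xi,i}$, for $\xi\in\Xi$ and $1\le i\le d'$, be unit vectors with $|\xi(v_{\xi,i})|\ge\delta$. Then for every $h$, the operator $\Delta_h^m$ is a sum of at most $C$ operators of the form
\[\pm\,\mathsf T_u\prod_{i=1}^{d'}\Delta^{k+1}_{t_iv_{\xi,i}},\qquad\xi\in\Xi,\quad|u|,|t_i|\le C|h|.\]
\end{lem}

\begin{proof}
Let $\Xi$ be a $\delta/2$-net of the unit sphere of the dual space. Consider a function $\sigma:\Xi\to\{1,\dots,d'\}$. Every unit form has modulus at least $\delta/2$ on one of the vectors $v_{\xi,\sigma(\xi)}$. By duality, $h=\sum_\xi t_\xi v_{\xi,\sigma(\xi)}$ with $\sum|t_\xi|\le2|h|/\delta$. Telescoping gives
\[\Delta_h=\sum_\xi\mathsf T_{u_\xi}\Delta_{t_\xi v_{\xi,\sigma(\xi)}},\qquad|u_\xi|\le2|h|/\delta.\]
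Put $m_0=k|\Xi|+1$. Each monomial in the expansion of $\Delta_h^{m_0}$ contains $\Delta^{k+1}_{t_\xi v_{\xi,\sigma(\xi)}}$ for some $\xi$. We choose one such $\xi$, and say that the monomial \emph{marks} the pair $(\xi,\sigma(\xi))$.

Multiply these expansions over all $\sigma$. This expands $\Delta_h^m$ with $m=m_0d'^{|\Xi|}$. In each resulting term, there is a $\xi$ for which all the pairs $(\xi,1),\dots,(\xi,d')$ are marked. Otherwise some $\sigma$ would select only unmarked pairs, whereas the factor coming from that $\sigma$ marks one of them. These $d'$ marks come from distinct factors. Expanding the remaining differences into translations gives the result.
\end{proof}

\section{Smoothness of rigid morphisms}

\subsection{Notations}

Let $(f,c)$ be a rigid morphism, and put $d=\dim M$, $d'=\dim M'$. Choose countably many disjoint coordinate domains in $M$ with $\mu$-conull union, and likewise in $M'$ for the measure $f_*\mu$. Place them disjointly in the unit balls of $\R^d$ and $\R^{d'}$, and call the resulting open sets $U$ and $U'$. Group elements become diffeomorphisms between open subsets of $U$ or of $U'$. We discard an invariant null set, so that the action is free, orbits and their images stay in $U$ and $U'$, and all identities hold everywhere. We extend $f$ by zero to $\R^d$.

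Fields now take values in $\Prob(\PP(\R^{d'}))$. They form a weak$^*$ compact metrizable subset of the dual of $L^1(\mu;C(\PP(\R^{d'})))$, on which $\Gamma$ acts by weak$^*$ continuous maps. A limit point of asymptotically equivariant fields is therefore equivariant. So rigidity implies:
\begin{itemize}
\item[$(*)$] there is no sequence of fields $m^j$ such that, for all $\gamma\in\Gamma$, the difference $m^j_{\gamma x}-Dc(\gamma,x)_*m^j_x$ tends to zero weakly, in measure with respect to $x$.
\end{itemize}
Here $Dc(\gamma,x)$ is the derivative of $c(\gamma,x)$ at $f(x)$. Up to the end of \S\ref{secmain} we assume that $\Gamma\act(M,\mu)$ is strongly ergodic.

\subsection{A random walk with bounded cocycles}

\begin{lem}\label{walk}
There are a Borel set $X$ of positive measure and measure preserving involutions $T_1,\dots,T_q$ of $X$ such that:
\begin{itemize}
\item[(a)] $X$ and $f(X)$ are relatively compact in $U$ and $U'$, and the density of $\mu$ is bounded above and away from zero on $X$;
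\item[(b)] $T_ix=\gamma_i(x)x$, where $\gamma_i(x)\in\Gamma$ and $c(\gamma_i(x),x)$ take finitely many values;
\item[(c)] the operator $Pu=\frac1q\sum_iu\circ T_i$ has norm $\lambda<1$ on $L^2_0(X)$;
\item[(d)] no field on $X$ is equivariant under all the $T_i$.
\end{itemize}
\end{lem}

\begin{proof}
By $(*)$ there are a finite set $S_0\subset\Gamma$ and $0<\epsilon\le1/10$ with the following property. If $\mu(X)\ge1-2\epsilon$, no field satisfies the equivariance relation for all $s\in S_0$ and almost all $x\in X\cap s^{-1}X$.

By strong ergodicity there are a finite symmetric set $S\supset S_0$ and $\kappa>0$ such that, writing $b(A,A')=\sum_{s\in S}\mu(A\cap s^{-1}A')$,
\[b(A,A^c)\ge\kappa\quad\text{whenever }\epsilon\le\mu(A)\le1-\epsilon.\]
Choose a set $Y$ which satisfies (a), on which $c(s,\cdot)$ takes finitely many values for each $s\in S$, and such that $\mu(Y^c)<\min(\epsilon,\kappa/(2|S|))$.

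Call $A\subset Y$ \emph{thin} if $\mu(A)\le3/4$ and $b(A,Y\setminus A)\le\frac\kappa2\mu(A)$. A thin set has $b(A,A^c)<\kappa$, hence $\mu(A)<\epsilon$. Increasing unions of thin sets are thin, so there is a thin set $A$ which is maximal modulo null sets. Put $X=Y\setminus A$. If $A'\subset X$ and $0<\mu(A')\le1/2$, then $A\cup A'$ is not thin, and therefore
\begin{equation}\label{cheeger}
b(A',X\setminus A')>\tfrac\kappa2\mu(A').
\end{equation}

The graph on $X$ with edges $\{x,sx\}$, $s\in S$, has bounded degree. So it is a finite union of Borel matchings. Take the corresponding involutions, together with as many copies of the identity. Then (b) holds, and (d) holds because $\mu(X)\ge1-2\epsilon$. The operator $P$ is self-adjoint and non-negative, so (c) follows from \eqref{cheeger} and Cheeger's inequality \cite{LS}.
\end{proof}

We write $\mu_X$ for the normalized restriction of $\mu$ to $X$.

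\subsection{A set on which estimates can be iterated}

Given sets $K,Z$ and $(\gamma,\gamma')\in\Gamma\times\Gamma'$, put
\[E(\gamma,\gamma')=\{y\in Z\cap X:\ \gamma y\in K,\ c(\gamma,y)=\gamma'\}.\]

\begin{lem}\label{core}
There are $\delta,\chi>0$ such that, for all $\varepsilon,\eta\in(0,1)$, there are $\zeta>0$ and $n_0$ with the following property. Let $n\ge n_0$ and let $Z\subset U$ be compact with $\mu(Z)>1-\zeta$. Then there are a Borel set $K\subset Z\cap X$ of positive measure, a radius $0<r_0<1$ and a finite set $\Pi\subset\Gamma\times\Gamma'$ such that the following hold for every $x\in K$ and every unit vector $a\in\R^{d'}$.
\begin{itemize}
\item[(i)] For every $r\le r_0$ and every unit form $\xi$, there are $(\gamma,\gamma')\in\Pi$ and a unit vector $v$ with
\begin{equation}\label{adm}
\begin{gathered}
\gamma x\in X,\qquad c(\gamma,x)=\gamma',\qquad|B(x,r)\setminus E(\gamma,\gamma')|\le\eta|B(x,r)|,\\
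|\xi(v)|\ge\delta,\qquad|D\gamma(x)v|\le e^{\varepsilon n},
\end{gathered}
\end{equation}
and $|D\gamma'(f(x))a|\ge e^{\chi n}$.
\item[(ii)] For every $y\in K\cap B(x,r_0)$, there is $(\gamma,\gamma')\in\Pi$ with $x,y\in E(\gamma,\gamma')$ and $|D\gamma'(f(x))a|\ge e^{\chi n}$.
\end{itemize}
\end{lem}

The point is that the moves end in $K$ itself, and that $\eta$ may be chosen after $\delta$.

\begin{proof}
Apply Lemma \ref{lyap} to the two derivative cocycles over the walk of Lemma \ref{walk}. Denote them by $B$ on $\R^d$ and $B'$ on $\R^{d'}$, and the associated subspaces by $W_\omega(x)$ and $W'_\omega(x)$. By compactness of the unit spheres, for almost every $x$ there is $\delta>0$ such that, for all unit $\xi$ and $a$,
\begin{equation}\label{genpos}
\Pr\big(\|\xi|_{W_\omega(x)}\|\ge\delta\big)\ge0.99,\qquad
\Pr\big(\dist(a,W'_\omega(x))\ge\delta\big)\ge0.99.
\end{equation}
Fix $\delta$ so that this holds on a Borel set $X_1\subset X$ with $\mu_X(X_1)\ge0.99$. Let $2\chi$ be the smallest positive exponent of $B'$. By Oseledets' theorem, for almost every $(x,\omega)$ and all large $n$,
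\begin{equation}\label{osel}
\|B^n_\omega(x)|_{W_\omega(x)}\|\le e^{\varepsilon n},\qquad
|B'^n_\omega(x)a|\ge\delta^{-1}e^{\chi n}\dist(a,W'_\omega(x))\ \text{ for all }a.
\end{equation}
Let $D_*$ be the set of $x\in X_1$ for which the event
\begin{equation}\label{event}
\text{\eqref{osel} holds at time $n$, and }T^n_\omega x\in X_1
\end{equation}
has probability less than $0.9$. Since $P^n1_{X_1}\to\mu_X(X_1)$ in $L^2$, we have $\mu_X(D_*)\to0$ as $n\to\infty$.

Fix $n$. Write $T^n_\omega x=\gamma_\omega(x)x$, and let $\Pi$ be the finite set of values of $\big(\gamma_\omega(x),c(\gamma_\omega(x),x)\big)$. There is a finite partition of $X_1$ on whose atoms these pairs and the functions $1_{X_1}\circ T^n_\omega$ are constant, for all $\omega$. Choose a compact subset of the intersection of each atom with $Z$, so that their union $Z_1$ contains almost all the measure of $X_1\cap Z$. Take $r_0$ smaller than the distances between these compact sets, and smaller than the distance from $X$ to $U^c$. Let $D_0$ be the union of $D_*$, of $X_1\setminus Z_1$, and of the set of $x\in Z_1$ such that
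\[|B(x,r)\setminus Z_1|>\tfrac\eta2|B(x,r)|\quad\text{for some }r\le r_0.\]
By the Lebesgue density theorem, $\mu_X(D_0)$ is as small as we wish if $n$ is large, $\zeta$ is small, $Z_1$ is large and $r_0$ is small.

Extend functions on $X$ by zero. Let $\mathcal Mu$ be the maximum of $|u|$ and of the centred Hardy--Littlewood maximal function of $u$. Define an increasing sequence of sets by
\[D_{j+1}=D_0\cup\{x\in X_1:\ \mathcal M(P^n1_{D_j})(x)>\eta/100\}.\]
By Lemma \ref{walk}(c), $\|P^n1_{D_j}\|_2^2\le(\mu_X(D_j)+\lambda^{2n})\mu_X(D_j)$. The maximal inequality in $L^2$ and Lemma \ref{walk}(a) give a constant $C_X$, depending only on $X$, with
\[\mu_X(D_{j+1})\le\mu_X(D_0)+C_X\eta^{-2}\big(\mu_X(D_j)+\lambda^{2n}\big)\mu_X(D_j).\]
We arrange that $C_X\eta^{-2}(2\mu_X(D_0)+\lambda^{2n})\le1/2$ and $\mu_X(D_0)\le1/4$. Then $\mu_X(D_j)\le2\mu_X(D_0)$ for all $j$. Put $D=\bigcup D_j$ and $K=X_1\setminus D$. The set $K$ has positive measure, and by monotone convergence
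\begin{equation}\label{max}
\mathcal M(P^n1_D)\le\eta/100\quad\text{at every point of }K.
\end{equation}

Let $x\in K$ and $r\le r_0$. By \eqref{max} and Markov's inequality, with probability at least $0.98$ the set $\{y\in B(x,r)\cap X:T^n_\omega y\in D\}$ has measure at most $\frac\eta2|B(x,r)|$. Choose $\omega$ in this event, in \eqref{event} and in the two events of \eqref{genpos}. Put $\gamma=\gamma_\omega(x)$ and $\gamma'=c(\gamma,x)$. Every $y\in Z_1\cap B(x,r)$ lies in the same atom as $x$. So it belongs to $E(\gamma,\gamma')$ unless $T^n_\omega y\in D$. Taking for $v$ a unit vector of $W_\omega(x)$ with $|\xi(v)|\ge\delta$, we get (i).

For (ii), inequality \eqref{max} shows that each of the events $T^n_\omega x\in D$ and $T^n_\omega y\in D$ has probability at most $0.01$. We conclude in the same way.
\end{proof}

\subsection{Proof of Theorem \ref{thmD}}\label{secmain}

Let $\alpha>0$ be a non-integer. Say that $f$ is \emph{of class $\alpha$} if it agrees with a $C^\alpha$ map on a set of positive measure. By ergodicity and the relation $f(\gamma x)=c(\gamma,x)f(x)$, the same then holds on each of countably many sets with conull union. Gluing, we find for each $\zeta>0$ a compact set $Z\subset U$ with $\mu(Z)>1-\zeta$ and a map $g\in C^\alpha(\R^d,\R^{d'})$ equal to $f$ on $Z$.

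\medskip

\emph{Step 1: $f$ is of class $\alpha$ for some $\alpha>0$.}
Apply Lemma \ref{core} with $\varepsilon=\eta=1/2$, with $e^{\chi n}\ge3$, and with a set $Z$ on which $f$ is continuous. Let
\[\osc(r)=\sup\{|f(x)-f(y)|:\ x,y\in K,\ |x-y|\le r\}.\]
If $x,y\in K$ are close enough and $f(x)\ne f(y)$, apply (ii) with $a$ proportional to $f(y)-f(x)$. We get $\gamma x,\gamma y\in K$ with
\[|f(\gamma x)-f(\gamma y)|=|\gamma'f(x)-\gamma'f(y)|\ge2|f(x)-f(y)|,\qquad|\gamma x-\gamma y|\le C'|x-y|,\]
where $C'\ge2$ does not depend on $x,y$. Hence $\osc(r)\le\frac12\osc(C'r)$ for small $r$. So $f|_K$ is H\"older, and extends to a H\"older map on $\R^d$.

\medskip

\emph{Step 2: if $f$ is of class $\alpha$, and $\beta$ is a non-integer with $\alpha<\beta\le\alpha+\min(\alpha,1)$, then $f$ is of class $\beta$.}

Put $k=\lfloor\beta\rfloor$ and $\varepsilon=\chi/(2\beta)$, and take $m,\Xi$ from Lemma \ref{alg}. The letter $C$ will denote constants depending only on $d,d',\delta,\alpha,\beta$. We choose $\eta\le\vartheta$ small in terms of these constants, and then $n\ge n_0$ large. Next we choose $Z$ and $g$ as above, and $K,r_0,\Pi$ by Lemma \ref{core}. The constants $C'$ and the small radius $r_1$ may depend on all these choices. They never depend on the point $x$, on the radius $r$, or on the parameter $\theta$ below.

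\smallskip

\emph{(a) The quantity to be bounded.} Fix $0<\theta\le1$ and put $\varphi(r)=r^\beta+\theta r^\alpha$. Let $N-1$ be the infimum of the numbers $t$ such that, for all $x\in K$ and $r\le r_0$, a polynomial of degree at most $k$ fits $f$ on $B(x,r)$ within $t\varphi(r)$.

By \eqref{adm}, the set $Z$ fills all but a proportion $\eta$ of such a ball. So the Taylor polynomial of $g$ at $x$ fits $f$ on it within $C'r^\alpha$. Hence $N$ is finite, and we can choose polynomials $Q_{x,r}$ of degree at most $k$ which fit within $\min(N\varphi(r),C'r^\alpha)$. Comparison with the Taylor polynomial through \eqref{remez} gives, on $B(x,r)$,
\begin{equation}\label{apriori}
|Q_{x,r}-f(x)|\le C'r^{\min(\alpha,1)},\qquad|D^jQ_{x,r}|\le C'r^{\min(0,\alpha-j)}.
\end{equation}
In particular $Q_{x,r}(x)\to f(x)$ as $r\to0$. Summing \eqref{remez} over the radii $2^{-i}r$ gives $|f(x)-Q_{x,r}(x)|\le CN\varphi(r)$. Applying this at $z$, and comparing $Q_{z,r/2}$ with $Q_{x,r}$, we obtain
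\begin{equation}\label{onK}
|f(z)-Q_{x,r}(z)|\le CN\varphi(r)\qquad\text{for all }z\in K\cap B(x,r/2).
\end{equation}
We shall prove that $N\le C'$.

\smallskip

\emph{(b) One component along one line.} Fix $x\in K$ and $r\le r_1$. Let $(\gamma,\gamma',v)$ satisfy \eqref{adm} for some $\xi$, and let $\ell=\ell'\circ D\gamma'(f(x))$, where $\ell'$ is a linear form of norm at most $1$. Suppose that the points $y_j=y+jtv$, $0\le j\le k+1$, lie in $B(x,r)\cap E(\gamma,\gamma')$. We claim that
\begin{equation}\label{line}
|\ell(\Delta^{k+1}_{tv}f(y))|\le\Theta:=(CNe^{\chi n/2}+C')\varphi(r).
\end{equation}

Put $\rho=8e^{\varepsilon n}r$, so that $\varphi(\rho)\le Ce^{\chi n/2}\varphi(r)$. If $r_1$ is small, then $\rho\le r_0$ and $\gamma$ maps the segment $[y_0,y_{k+1}]$ into $B(\gamma y,\rho/2)$. Let $Q=Q_{\gamma y,\rho}$. The derivative of $\ell\circ\gamma'^{-1}$ at $\gamma'f(x)$ is $\ell'$. So this function is $2$-Lipschitz on a ball around $\gamma'f(x)$ of radius $1/C'$. By \eqref{apriori} and the continuity of $f$ on $Z$, for small $r_1$ this ball contains the points $f(\gamma y_j)$ and the values of $Q$ on $B(\gamma y,\rho)$. Since $f(y_j)=\gamma'^{-1}f(\gamma y_j)$ and $\gamma y_j\in K$, inequality \eqref{onK} gives
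\[|\ell(f(y_j))-\Psi(y_j)|\le CN\varphi(\rho),\qquad\text{where }\Psi=\ell\circ\gamma'^{-1}\circ Q\circ\gamma.\]

It remains to see that $|\Delta_{tv}^{k+1}\Psi(y)|\le C'r^\beta$. By the chain rule, $|D^{k+1}\Psi|$ is at most $C'$ times a sum of products $|D^{j_1}Q|\cdots|D^{j_l}Q|$, with $1\le j_i\le k$ and $\sum j_i\le k+1$. We use \eqref{apriori}. If all $j_i<\alpha$, the product is at most $C'$. Otherwise some $j_i$ equals $k$, because $k-1<\beta-1\le\alpha$. There is then at most one other factor, and it has order $1$. In this case $r^{k+1}$ times the product is at most $C'r^{\alpha+\min(1,\alpha)}\le C'r^\beta$. This proves \eqref{line}.

\smallskip

\emph{(c) All components in all directions.} Keep $x$ and $r$ fixed, and let $\xi\in\Xi$. Let $\mathcal L$ be the compact set of all forms $\ell$ obtained in (b) from this $\xi$. By Lemma \ref{core}(i), $\max_{\ell\in\mathcal L}|\ell(a)|\ge e^{\chi n}|a|$ for all $a\in\R^{d'}$. Choose $\ell_1,\dots,\ell_{d'}\in\mathcal L$ with the largest possible determinant in absolute value. By Cramer's rule, every element of $\mathcal L$ is a combination of them with coefficients in $[-1,1]$. Therefore
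\[|a|\le e^{-\chi n}\sum_{i=1}^{d'}|\ell_i(a)|\qquad\text{for all }a\in\R^{d'}.\]
Let $(\gamma_{\xi,i},\gamma'_{\xi,i},v_{\xi,i})$ be the triple which produces $\ell_i$. Put
\[E=B(x,r)\cap\bigcap_{\xi,i}E(\gamma_{\xi,i},\gamma'_{\xi,i}),\qquad\text{so that }|B(x,r)\setminus E|\le C\eta r^d.\]
Apply the preceding inequality to $a=\prod_i\Delta^{k+1}_{t_iv_{\xi,i}}f(y)$, and estimate $\ell_i(a)$ by applying \eqref{line} to the $i$-th factor. We get $|a|\le Ce^{-\chi n}\Theta$, provided all the points at which $f$ is evaluated lie in $E$.

By Lemma \ref{alg} it follows that
\[|\Delta_h^mf(y)|\le Ce^{-\chi n}\Theta\]
whenever $y+w\in E$ for all $w$ in a certain set of at most $C$ vectors. These vectors do not depend on $y$, and have length at most $C|h|$. So, for each $h$ with $|h|\le r/C$, the inequality holds for all $y\in B(x,r/2)$ outside a set of measure $C\eta r^d$. If $\eta$ was chosen small enough, Lemma \ref{test} applies after rescaling. It gives a polynomial of degree less than $m$ which fits $f$ on $B(x,r/C)$ within $Ce^{-\chi n}\Theta$.

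\smallskip

\emph{(d) Conclusion.} We have shown that, for $x\in K$ and $r\le r_1/C$, a polynomial of degree less than $m$ fits $f$ on $B(x,r)$ within $(CNe^{-\chi n/2}+C')\varphi(r)$. By Lemma \ref{lower} the degree can be lowered to $k$, at the cost of changing $C$ and $C'$. For $r_1/C\le r\le r_0$ the zero polynomial fits within $C'\varphi(r)$. Hence
\[N\le CNe^{-\chi n/2}+C'.\]
We choose $n$ so large that $Ce^{-\chi n/2}\le1/2$. Since $N$ is finite, $N\le2C'$, for every $\theta$.

Take $\theta=r^{\beta-\alpha}$. We obtain, for all $x\in K$ and $r\le r_0$, a polynomial $Q_{x,r}$ of degree at most $k$ which fits $f$ on $B(x,r)$ within $C'r^\beta$. Since $\beta>k$, inequality \eqref{remez} shows that $Q_{x,r}$ converges as $r\to0$ to a polynomial $Q_x$ with bounded coefficients, and that $|Q_x-Q_{x,r}|\le C'r^\beta$ on $B(x,r)$. Moreover $Q_x(x)=f(x)$. For $x,z\in K$ with $|x-z|\le r_0/2$, apply \eqref{remez} with $r=2|x-z|$ to get
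\[|D^j(Q_x-Q_z)(z)|\le C'|x-z|^{\beta-j},\qquad0\le j\le k.\]
By Whitney's extension theorem \cite[Ch.~VI]{Ste}, $f|_K$ extends to a $C^\beta$ map. This completes Step 2.

\medskip

\emph{Step 3.} By Steps 1 and 2, $f$ is of class $\alpha$ for arbitrarily large $\alpha$. Given $\zeta>0$, we can thus find a compact set $Z$ with $\mu(Z)>1-\zeta$, and maps $g_j\in C^j$ for all $j$, each equal to $f$ on $Z$. At density points of $Z$ the derivatives of the $g_j$ agree wherever they are defined. On any compact set of density points they therefore form a $C^\infty$ Whitney jet, which extends to a $C^\infty$ map \cite{Whi}. So $f$ is piecewise smooth. \hfill$\square$

\subsection{Proof of Proposition \ref{propE}}

Let $\nu=f_*\mu$. If $\nu$ has an atom $z$, then by ergodicity $f$ takes its values in $\Gamma'z$ almost everywhere. Assume that $\nu$ has no atom. We shall contradict $(*)$.

Let $g$ be a smooth map which agrees with $f$ on a set $A$. At almost every point of $A$, all derivatives of $g$ of positive order vanish. On a compact set of such points we have $|f(x)-f(y)|\le C_j|x-y|^j$ for all $j$. So $\nu$ is carried by countably many sets of upper box dimension zero. Consequently, for every measure $\nu_1\le\nu$,
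\begin{equation}\label{dimzero}
\log\nu_1(B(z,r))=o(\log r)\quad\text{as }r\to0,\text{ for $\nu_1$-almost every }z.
\end{equation}

Let $m_{z,j}$ be the law of the line spanned by $y-z$, when $y$ is distributed according to the normalized restriction of $\nu$ to $B(z,2^{-j})$. Fix $(\gamma,\gamma')$, and let $\nu_1$ be the image under $f$ of the restriction of $\mu$ to $\{x:c(\gamma,x)=\gamma'\}$. Then $\nu_1\le\nu$ and $\gamma'_*\nu_1\le\nu$. By the Besicovitch differentiation theorem, for $\nu_1$-almost every $z$, we change $m_{z,j}$ and $m_{\gamma'z,j}$ by $o(1)$ in total variation if we compute them with $\nu_1$ and $\gamma'_*\nu_1$ respectively.

For some $p$ and all large $j$, both $B(z,2^{-j})$ and $\gamma'^{-1}B(\gamma'z,2^{-j})$ lie between $B(z,2^{-j-p})$ and $B(z,2^{-j+p})$. By \eqref{dimzero}, the ratio of the $\nu_1$-measures of these two balls tends to $1$ along a set of integers $j$ of density one. Along that set, $m_{\gamma'z,j}-D\gamma'(z)_*m_{z,j}\to0$ weakly. So the fields $x\mapsto\frac1J\sum_{j\le J}m_{f(x),j}$ contradict $(*)$. \hfill$\square$

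\section{Classification of rigid actions}

\subsection{Preliminaries}

Let $G,\Gamma,\Lambda$ be as in Theorem \ref{thmB}. The group $H=\Gamma\times\Lambda$ acts on $G$ by $(\gamma,\lambda)x=\gamma x\lambda^{-1}$.

\begin{lem}\label{homog}
\begin{itemize}
\item[(i)] $\Gamma\act G/\Lambda$ is a strongly ergodic and tangentially rigid smooth action. The action of $H$ on $G$ is essentially free and ergodic.
\item[(ii)] Let $V$ be a tensor space built from $\g$ and $\g^*$. Every $\Gamma$-equivariant measurable map $G/\Lambda\to V$ is essentially constant, and its value is fixed by $G$.
\item[(iii)] Every $H$-equivariant measurable map from $G$ to a countable $H$-set is essentially constant.
\end{itemize}
\end{lem}

\begin{proof}
(i) Freeness holds because $G$ is connected with trivial centre. By Furstenberg's lemma and Zariski density, $\Gamma$ preserves no probability measure on $\PP(\g)$; see \cite[\S4]{Bou2}. This gives tangential rigidity, and shows that the closure of $\Gamma$ is not amenable. The group $G$ has a spectral gap on $L^2_0(G/\Lambda)$ \cite{Bek}. Hence so does every subgroup with non-amenable closure \cite[Theorem C]{Sha}.

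(ii) The image measure is a $\Gamma$-invariant probability measure on $V$. So $\Gamma$ acts on the span of its support through a relatively compact group. By Zariski density, $G$ preserves this span and a Euclidean norm on it. Therefore $G$ acts trivially on it, and we conclude by ergodicity.

(iii) We use the Mautner phenomenon. Let $\pi$ be the map, and put
\[w(g)=\mu\{x\Lambda:\pi(gx)\ne\pi(x)\}.\]
The function $w$ is symmetric, subadditive and continuous, and it is invariant under conjugation by $\Gamma$. So $\{w=0\}$ is a closed subgroup normalized by $\Gamma$. Since $\Ad\Gamma$ is unbounded in $\mathrm{SL}(\g)$, there are $\gamma_j\in\Gamma$ and unit vectors $Y_j\to Y$ with $\Ad(\gamma_j)Y_j\to0$. Then $w(\exp tY)=\lim w(\exp t\Ad(\gamma_j)Y_j)=0$ for all $t$. Thus the Lie algebra of $\{w=0\}$ is a non-zero ideal. So $w=0$ on $G$, and $\pi$ is essentially constant.
\end{proof}

\subsection{Proof of Theorems \ref{thmA} and \ref{thmB}}

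\textbf{Proof of Theorem \ref{thmA}.}
Let $f:A\to A'$ be a stable orbit equivalence. Extend it to $M$ by first moving each point into $A$ along its orbit. By freeness we obtain a morphism $(f,c)$. Strong ergodicity is invariant under stable orbit equivalence, so $\Gamma\act(M,\mu)$ is strongly ergodic.

An equivariant field for $(f,c)$ would define a family of measures over $A'$, equivariant for the restricted orbit relation. This family would extend equivariantly to $M'$, and its integral would be an invariant probability measure on $\PP(TM')$ above $\mu'$. So $(f,c)$ is rigid, and $f$ is piecewise smooth by Theorem \ref{thmD}.

As $f$ is nonsingular and $\mu'$ is absolutely continuous, Sard's theorem shows that $Df$ is surjective almost everywhere. By Fubini's theorem, a submersion with fibres of positive dimension is not injective on any set of positive measure. So $\dim M=\dim M'$, and $f$ is piecewise a diffeomorphism. \hfill$\square$

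\medskip

\textbf{Proof of Theorem \ref{thmB}.}
Identify $G/\Lambda$ with a fundamental domain in $G$. The orbit relation of $\Gamma$ becomes the restriction of that of $H$, and similarly for $H'=\Gamma'\times\Lambda'$. Let $\Sigma$ be the set of maps $G\to G'$ of the form $x\mapsto a\tau(x)^{\pm1}b$, with $\tau$ an isomorphism. Condition (ii) says precisely that $\sigma H\sigma^{-1}=H'$ for some $\sigma\in\Sigma$. So it implies (i).

Conversely, extend a stable orbit equivalence to a map $F:G\to G'$ such that, on a conull set, $F(x)$ and $F(y)$ lie in the same $H'$-orbit exactly when $x$ and $y$ lie in the same $H$-orbit. For $h=(\gamma,\lambda)$ we have
\[F(hx)=\gamma'F(x)\lambda'^{-1},\]
where $(\gamma',\lambda')$ is a cocycle depending on $(h,x)$. By Theorem \ref{thmA} and Lemma \ref{homog}(i), $F$ is piecewise a diffeomorphism. We use matrix notation and put $\Omega=dx\,x^{-1}$. Identities between differential forms are understood almost everywhere. They may be differentiated, since two smooth forms which agree on a set have the same derivative at its density points.

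\smallskip

\emph{The derivative of $F$.} Write $dF\,F^{-1}=L_x\circ\Omega$, where $L_x:\g\to\g'$ is invertible. Then
\[L_{hx}=\Ad(\gamma')\,L_x\,\Ad(\gamma)^{-1}.\]
Pull back the bracket of $\g'$ by $L_x$. This gives a $\Gamma$-equivariant map from $G/\Lambda$ to $\mathrm{Hom}(\Lambda^2\g,\g)$. By Lemma \ref{homog}(ii), it is a constant $G$-invariant simple Lie bracket $\{\cdot,\cdot\}$ on $\g$.

Each $\ad Y$ is a derivation of this bracket, so $\ad Y=\{tY,\cdot\}$ for a unique vector $tY$. The map $t$ is non-zero and commutes with $\Ad G$. It therefore lies in the commutant $\mathbb K$ of $\Ad G$. Recall that $\mathbb K$ is $\R$ or $\mathbb C$, and that the bracket of $\g$ is $\mathbb K$-bilinear. Moreover $t$ is an isomorphism from $(\g,[\cdot,\cdot])$ to $(\g,\{\cdot,\cdot\})$. So $L_xt$ is a Lie algebra isomorphism $\g\to\g'$.

The isomorphisms $\g\to\g'$ form finitely many $\Ad G'$-orbits. The orbit of $L_xt$ is an $H$-invariant function of $x$, hence constant. Identify $G'$ with $G$ by means of an isomorphism in this orbit. With $s=t^{-1}$ we obtain
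\[L_x=\Ad(\phi(x))\,s,\qquad\phi(hx)=\gamma'\phi(x)\gamma^{-1},\]
where $\phi:G\to G$ is piecewise smooth, because $L$ is.

\smallskip

\emph{The structure equations.} Write $\phi^{-1}d\phi=u_x\circ\Omega$. Then $u_{hx}=\Ad(\gamma)u_x\Ad(\gamma)^{-1}$. By Lemma \ref{homog}(ii), $u_x$ is a constant $u\in\mathbb K$. Put $\psi=\phi^{-1}F$. We have
\[d(\phi^{-1})\,\phi=-u\,\Omega,\qquad d\psi\,\psi^{-1}=(s-u)\,\Omega.\]
These two forms, like $\Omega$, satisfy the Maurer--Cartan equation $d\varpi=\frac12[\varpi,\varpi]$. Hence $-u$ and $s-u$ both belong to $\{0,1\}$. Since $s\ne0$, there are two cases:
\begin{itemize}
\item $u=0$ and $s=1$. Then $\phi(x)$ and $x^{-1}\psi(x)$ have zero derivative, and we write $F(x)=\phi(x)\cdot x\cdot(x^{-1}\psi(x))$.
\item $u=s=-1$. Then $\phi(x)x$ and $\psi(x)$ have zero derivative, and we write $F(x)=(\phi(x)x)\cdot x^{-1}\cdot\psi(x)$.
\end{itemize}

Under $h$, the four maps $\phi(x)$, $x^{-1}\psi(x)$, $\phi(x)x$, $\psi(x)$ are multiplied on the left and on the right by
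\[(\gamma',\gamma^{-1}),\qquad(\lambda,\lambda'^{-1}),\qquad(\gamma',\lambda^{-1}),\qquad(\gamma,\lambda'^{-1})\]
respectively. So each of them, restricted to the fundamental domain, is a morphism from $\Gamma\act G/\Lambda$ to a two-sided action of a countable group on $G$. In the right-invariant frame, its derivative cocycle is $\Ad\gamma'$, $\Ad\lambda$ or $\Ad\gamma$. All three are cohomologous to $\Ad\gamma$, because $\gamma'=\phi(hx)\gamma\phi(x)^{-1}$ and $\lambda=(hx)^{-1}\gamma x$. By Lemma \ref{homog}(i) the four morphisms are rigid. By Proposition \ref{propE}, those with zero derivative take countably many values. Therefore $F(x)=\sigma_x(x)$ almost everywhere, where $x\mapsto\sigma_x\in\Sigma$ is measurable and takes countably many values.

\smallskip

\emph{Conclusion.} The elements of $\Sigma$ are analytic, so two distinct ones agree only on a null set. Hence $\sigma_{hx}\circ h\in H'\sigma_x$ almost everywhere. Thus $x\mapsto H'\sigma_x$ is an $H$-equivariant map to a countable subset of $H'\backslash\Sigma$. By Lemma \ref{homog}(iii) it is constant, equal to $H'\sigma$. So $\sigma H\sigma^{-1}\subset H'$, and $F(x)\in H'\sigma(x)$ almost everywhere.

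Finally let $h'\in H'$. The map $F$ separates $H$-orbits, hence so does $\sigma$ on a conull set. Therefore $\sigma^{-1}h'\sigma(x)\in Hx$ for almost every $x$. By analyticity, $\sigma^{-1}h'\sigma\in H$. So $\sigma H\sigma^{-1}=H'$. This is (ii), and the last assertion of the theorem is proved as well. \hfill$\square$

\subsection{Application}

Take $(G',\Gamma',\Lambda')=(G,\Gamma,\Lambda)$ in Theorem \ref{thmB}. Then $\Sigma$ is a group, and all its elements preserve Haar measure. So the orbit relation of $\Gamma\act G/\Lambda$ has trivial fundamental group, and its outer automorphism group is $N_\Sigma(H)/H$.

\medskip

\textbf{Proof of Corollary \ref{corC}.}
A Zariski-dense discrete subgroup of a simple Lie group of rank one with trivial centre is non-amenable, weakly amenable and bi-exact. By \cite[Theorem 1.1]{PV}, the crossed product of any free ergodic probability measure preserving action of such a group has a unique Cartan subalgebra up to unitary conjugacy. The same is then true of its amplifications. So a stable isomorphism of the factors yields a stable orbit equivalence with the same amplification constant. The converse is always true. The corollary now follows from Theorem \ref{thmB} and the preceding paragraph. \hfill$\square$

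\medskip

The same argument applies to Theorem \ref{thmA}. Suppose there that $\Gamma'$ is a non-elementary hyperbolic group, for instance a non-abelian free group of finite rank. If $L^\infty(M)\rtimes\Gamma$ and $L^\infty(M')\rtimes\Gamma'$ are stably isomorphic, then the two orbit relations are identified by a piecewise diffeomorphism, and $\dim M=\dim M'$.

\end{document}
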